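# Closed orbits in Morse–Bott wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low energy levels of a Hamiltonian near a compact Morse–Bott minimum $M$, on which the symplectic form may degenerate and change rank. By separating the cyclotron motion from its guiding center on the loop space, we reduce the search for periodic orbits to a finite-dimensional effective function. We deduce that every low level carries a periodic orbit unless $M$ is coisotropic. If the linearized flow has $n$ non-zero frequencies at each point of $M$ and the orbits are nondegenerate, their number is at least $n$ times the sum of the Betti numbers of $M$. This bound is optimal, and the frequencies may cross and resonate in any way. It applies to every symplectic magnetic field, for every metric.

## 1. Introduction

### 1.1. Motivation and context

Near a nondegenerate minimum of a Hamiltonian with $n$ degrees of freedom, every energy level carries at least $n$ periodic orbits. This is the theorem of Weinstein and Moser [26, 21]. For a charged particle in a magnetic field, the minimum is attained along the whole configuration space. Arnold [2] asked for lower bounds, in terms of the topology of that space, on the number of closed trajectories. On surfaces with a non-vanishing field, such bounds go back to Ginzburg [11].

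In higher dimension the question became that of extending the Weinstein–Moser theorem to a Morse–Bott minimum $M$. For symplectic $M$, Ginzburg–Kerman [13] and Kerman [18] obtained multiplicity results under restrictions on the frequencies along $M$. Without such restrictions, the existence of *one* orbit on every low level was proved with Floer homology by Ginzburg–Gürel [12] and, in full generality, by Usher [24]. For non-symplectic $M$, orbits were found on *almost every* low level by Schlenk [22] for magnetic flows, and by Gürel [15] for nowhere coisotropic minima in a class of ambient manifolds. For magnetic flows, one orbit on every low level has since been obtained by Lagrangian methods [3, 4].

To our knowledge, two problems have remained open. The first is existence on every low level for a general non-symplectic minimum. The second is multiplicity when the frequencies vary freely, even for symplectic magnetic fields. The expected bounds are $n\,\mathrm{SB}(M)$ for nondegenerate orbits and $\mathrm{CL}(M)+n$ in general. Here $\mathrm{SB}$ is the sum of the rational Betti numbers and $\mathrm{CL}$ is the cup-length over any field.

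We solve the first problem, and the second one for nondegenerate orbits. For degenerate orbits our results are partial (Remark 1.7).

The degenerate setting is motivated by the study of three-dimensional magnetic wells by Helffer, Kordyukov, Raymond and Vũ Ngọc [16]. There the symplectic form is necessarily degenerate on the minimum. They give different scales to different groups of variables, remove the cyclotron motion first, and then reduce the effective Hamiltonian again. Our reductions resemble this scheme, but take place on the space of loops instead of phase space.

### 1.2. Geometry of the well

Let $(W,\omega)$ be a symplectic manifold and $H\in C^\infty(W)$. The Hamiltonian vector field is defined by $\omega(\cdot,X_H)=dH$.

**Assumption 1.1.** The function $H$ and its differential vanish on a closed connected submanifold $M$, and the Hessian of $H$ is positive definite on the normal bundle $N=TW|_M/TM$.

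We replace $W$ by a small tubular neighborhood of $M$ and set $\Sigma_\varepsilon=\{H=\varepsilon^2/2\}$. The Hessian is a Euclidean metric on $N$. Let $S:T_qW\to N_q$ be the projection. Define $G_q:N_q\to T_qW$ and $B_q:N_q\to N_q$ by
$$\omega(\xi,G_q\nu)=\langle S\xi,\nu\rangle,\qquad B_q=SG_q .$$
The linearization of $X_H$ at $q$ is $G_qS$. The map $G_q$ is an isomorphism onto $(T_qM)^\omega$, and $\langle B_q\nu,\nu'\rangle=\omega(G_q\nu,G_q\nu')$. Hence $B_q$ is skew-symmetric, of rank
$$2n(q)=\operatorname{codim}M-\dim\big(T_qM\cap (T_qM)^\omega\big).\tag{1.1}$$
Its non-zero eigenvalues are $\pm ib_j(q)$, where $b_1(q)\ge\dots\ge b_{n(q)}(q)>0$ are the *frequencies*. We put $b_*=\max_q\|B_q\|$. Thus $b_*>0$ if and only if $M$ is not coisotropic.

The operator $\mathbf B=-iB$ is Hermitian on $N_{\mathbb C}=N\otimes\mathbb C$. On the projectivized bundle $\mathbb P(N_{\mathbb C})$ we consider
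$$g(q,[\theta])=\langle \mathbf B_q\theta,\theta\rangle/|\theta|^2 .$$

### 1.3. Rank and resonance assumptions

The existence theorem only uses $b_*>0$. Some of the multiplicity statements use the following assumptions.

**Assumption 1.2.** The number $n(q)=n\ge1$ does not depend on $q$.

This holds when $M$ is symplectic of codimension $2n$. Under Assumption 1.2, the positive eigenspaces of $\mathbf B$ add up to a smooth complex bundle $N^+$ of rank $n$.

**Assumption 1.3.** If $(q,[\theta])$ is a critical point of $g$ with value $y>0$, then none of $2y,3y,\dots$ is a frequency at $q$.

Under Assumption 1.2, this is automatic if $n=1$, or if $b_1<2b_n$ pointwise.

Periodic orbits are *distinct* if their images differ. An orbit of period $T$, not necessarily minimal, is *nondegenerate* if $1$ is not an eigenvalue of the corresponding linearized return map in $\Sigma_\varepsilon$.

### 1.4. Informal description of the results

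**1.4.1. Reduction to finitely many harmonics.** An orbit of bounded period on $\Sigma_\varepsilon$ is a loop of size $\varepsilon$ around a guiding center $q\in M$. We rescale the loop and leave $q$ at scale one. A Birkhoff normal form would require control of the resonances. On the loop space only finitely many harmonics can resonate, and we keep all of them. The rest is eliminated by the implicit function theorem.

Loops tangent to $M$ cannot be eliminated directly when $\omega|_M$ is degenerate. We handle this with a dual variable, as in Clarke's principle [8]. The reduction is in the tradition of [21, 27, 1].

**1.4.2. Resonant windows.** Critical points of the effective function may be iterates of the same orbit. However, a short window of periods contains at most one iterate of each orbit. We choose a window in which every essential critical value of $g$ appears through one of its harmonics. The leading term of the effective function has an extra circle symmetry, and the Smith–Borel inequality shows that these contributions cannot cancel.

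Simultaneous recurrence is a classical way to separate iterates [19]. Smith theory has been applied to periodic orbits in [23, 7], through the cyclic symmetry of iterated loops.

**1.4.3. Reduction to the first harmonic.** Under Assumption 1.3 the higher harmonics can also be removed. This leaves a function on $\mathbb P(N^+)$.

### 1.5. A count of periodic orbits

**Theorem 1.4.** *Suppose that Assumption 1.1 holds and that $M$ is not coisotropic. There exist $T,\varepsilon_0>0$ such that, for all $\varepsilon\in(0,\varepsilon_0)$, the number $\mathsf N_\varepsilon$ of distinct contractible periodic orbits on $\Sigma_\varepsilon$ of period at most $T$ satisfies the following.*

*(a) There is an orbit of period $2\pi/b_*+O(\varepsilon)$, and*
$$\mathsf N_\varepsilon\ \ge\ \max_{q\in M}\frac{b_1(q)+\dots+b_{n(q)}(q)}{b_*}\ \ge 1 .$$

*(b) Under Assumption 1.2, if the orbits on $\Sigma_\varepsilon$ of period at most $T$ (iterates included) are nondegenerate, then*
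$$\mathsf N_\varepsilon\ge n\,\mathrm{SB}(M).$$

*(c) Under Assumptions 1.2 and 1.3, $\mathsf N_\varepsilon$ is at least the minimal number of critical points of a smooth function on $\mathbb P(N^+)$. In particular $\mathsf N_\varepsilon\ge \mathrm{CL}(M)+n$.*

**Corollary 1.5.** *Let $\sigma$ be a closed $2$-form of constant rank $2n\ge2$ on a closed connected Riemannian manifold $M$. At every sufficiently small speed, the magnetic flow has at least two contractible closed orbits, and at least $n\,\mathrm{SB}(M)$ if its closed orbits are nondegenerate. If $n=1$, for instance for a non-vanishing field in dimension three, it has at least as many closed orbits as the minimal number of critical points of a smooth function on $M$.*

*Proof.* Take $T^*M$ with the canonical form twisted by $\sigma$, and $H=|p|^2/2$. The symplectic form restricts to $\sigma$ on the zero section, so (1.1) gives $2n(q)=\operatorname{rank}\sigma_q$. If $n\geq2$, the bound in (a) exceeds $1$. If $n=1$, then (c) applies with $\mathbb P(N^+)=M$. The nondegenerate bound is (b). ∎

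**Remark 1.6.** The hypothesis on $M$ cannot be dropped. Give $\mathbb T^3\times\mathbb R$ a translation-invariant symplectic form for which the tori $\mathbb T^3\times\{s\}$ have an irrational characteristic direction. Then $H=s^2/2$ has no non-constant periodic orbit.

The bound in (b) is attained. On $\mathbb{CP}^m\times\mathbb C^n$ take $H=h/(1-\varphi)$, where $h=\frac12\sum a_j|z_j|^2$ and $\varphi<1$ generates a linear flow on $\mathbb{CP}^m$ with frequencies $c_1,\dots,c_m$. Choose the $a_j$ rationally independent, and likewise the $c_i$. The level $\Sigma_\varepsilon$ is also a level of $h+\varepsilon^2\varphi/2$. For all but countably many $\varepsilon$ it therefore carries exactly $n(m+1)$ periodic orbits, all nondegenerate.

**Remark 1.7.** We do not prove the bound $\mathrm{CL}(M)+n$ when the orbits are degenerate and Assumption 1.3 fails. In that case we only have (a). In particular, (c) does not contain the resonant cases of [26, 18].

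### 1.6. Organization of the paper

Section 2 states the reductions and their consequences. Section 3 constructs the effective function. Section 4 treats resonant windows, and Section 5 the reduction to the first harmonic. The appendix lists the classical results that we use.

## 2. Statements of the main results

From now on $b_*>0$. We write $S^1=\mathbb R/2\pi\mathbb Z$. The symbol $\oint$ denotes the mean value over $S^1$, and $L^2$ products are taken with respect to it. Homology has rational coefficients.

For $K\ge1$, let $E_q$ be the space of loops in $N_q$ of the form
$$\theta(t)=\sqrt2\,\operatorname{Re}\sum_{k=1}^K\theta_ke^{ikt},\qquad \theta_k\in N_q\otimes\mathbb C .$$
Then $\|\theta\|^2=\sum|\theta_k|^2$. Time translation acts on $\theta_k$ with weight $k$. This action is locally free on the unit sphere bundle $S(E)$, which is compact. On $S(E)$ we set
$$f(q,\theta)=\sum_{k=1}^K\frac1k\langle\mathbf B_q\theta_k,\theta_k\rangle,\qquad X^s=\{f\ge1/s\}.$$

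**Theorem 2.1.** *Let $1/b_*<\bar s<(K+1)/b_*$. For small $|\varepsilon|$ there is an $S^1$-invariant function $F_\varepsilon$ on a fixed neighborhood of $X^{\bar s}$, smooth in $(\varepsilon,q,\theta)$, with*
$$F_0=1/f,$$
*and with the following properties for small $\varepsilon>0$.*

*(a) Each critical point $(q,\theta)\in X^{\bar s}$ of $F_\varepsilon$ determines a loop $\gamma:S^1\to\Sigma_\varepsilon$, within distance $O(\varepsilon)$ of $q$, such that*
$$\dot\gamma=\tau X_H(\gamma),\qquad \tau=F_\varepsilon(q,\theta)+O(\varepsilon).$$

*(b) The map $(q,\theta)\mapsto\gamma$ is injective and $S^1$-equivariant.*

*(c) If the resulting orbit of period $2\pi\tau$ is nondegenerate, then the critical circle through $(q,\theta)$ is nondegenerate in the sense of Bott.*

Suppose that $s<\bar s$ and that $1/s$ is a regular value of $f$. Since $F_\varepsilon\to F_0$ in $C^1$, for small $\varepsilon$ the number $s$ is a regular value of $F_\varepsilon$ on $X^{\bar s}$. Moreover $X^s_\varepsilon=X^{\bar s}\cap\{F_\varepsilon\le s\}$ is equivariantly diffeomorphic to $X^s$. The same holds for pairs of such sets.

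**Corollary 2.2.** *Item (a) of Theorem 1.4 holds.*

The next statement only concerns the leading term $f$.

**Theorem 2.3.** *Let $y_0\in(0,b_*)$ be a regular value of $g$, and let $\kappa>0$. There exist $K$ and $1/b_*<s_-<s_+<(K+1)/b_*$ such that $s_+-s_-<\kappa$, the numbers $1/s_\pm$ are regular values of $f$, and*
$$\dim H_*\big(X^{s_+}/S^1,\,X^{s_-}/S^1\big)\ \ge\ \dim H_*\big(\{g\ge y_0\}\big).$$

**Corollary 2.4.** *For such a $y_0$ there exist $T,\varepsilon_0>0$ with the following property. If $0<\varepsilon<\varepsilon_0$ and the orbits on $\Sigma_\varepsilon$ of period at most $T$ are nondegenerate, then $\mathsf N_\varepsilon\ge\dim H_*(\{g\ge y_0\})$. In particular, item (b) of Theorem 1.4 holds.*

The first assertion of Corollary 2.4 does not require constant rank. Our last reduction does.

**Theorem 2.5.** *Under Assumptions 1.2 and 1.3, there is a smooth family of functions $p_\varepsilon$ on $\mathbb P(N^+)$, with $p_0=1/g$, such that for small $\varepsilon>0$ distinct critical points of $p_\varepsilon$ give distinct contractible periodic orbits on $\Sigma_\varepsilon$, of uniformly bounded period.*

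**Corollary 2.6.** *Item (c) of Theorem 1.4 holds.*

Theorem 1.4 follows from the three corollaries by taking the largest $T$ and the smallest $\varepsilon_0$.

## 3. First reduction

### 3.1. Guiding center coordinates

By the Morse–Bott lemma [5], we may identify $W$ with a neighborhood of the zero section of $N$ so that $H(q,\nu)=|\nu|^2/2$. This gives a splitting $T_qW=T_qM\oplus N_q$. Choose a metric on $M$ and a metric connection on $N$.

For small $(x,\nu)\in T_qM\oplus N_q$, let $\Phi_q(x,\nu)$ be the parallel transport of $\nu$ along the geodesic $r\mapsto\exp_q(rx)$, $0\le r\le1$. The charts $\Phi_q$ depend smoothly on $q$ and satisfy
$$\Phi_q(0)=q,\qquad T_0\Phi_q=\mathrm{Id},\qquad H(\Phi_q(w))=\tfrac12|Sw|^2.\tag{3.1}$$
Let $\mathcal H_q$ be the space of loops $w=(x,\nu)\in H^1(S^1,T_qW)$ with $\oint x=0$.

**Lemma 3.1.** *For some $\eta>0$, the map $(q,w)\mapsto\Phi_q\circ w$ is a diffeomorphism from $\{(q,w):w\in\mathcal H_q,\ \|w\|_{H^1}<\eta\}$ onto an open subset of $H^1(S^1,W)$. It commutes with time translations.*

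*Proof.* The map is smooth. Its differential at $(q,0)$ is $(q',w')\mapsto q'+w'$, which is an isomorphism from $T_qM\oplus\mathcal H_q$ onto $H^1(S^1,T_qW)$. The map is also injective on the compact zero section. The inverse function theorem and compactness give $\eta$. Equivariance is clear. ∎

For a small loop $\gamma$, let $\mathcal A(\gamma)$ be $1/2\pi$ times the symplectic area of a small spanning disc. Then $d\mathcal A(\gamma)\xi=\oint\omega(\xi,\dot\gamma)$.

We now rescale the loop but not its center, and write $\gamma=\Phi_q(\varepsilon w)$. Using the radial primitive of $\Phi_q^*\omega$, we get $\mathcal A(\gamma)=\varepsilon^2a_\varepsilon(q,w)$ with
$$a_\varepsilon(q,w)=\oint\int_0^1 r\,(\Phi_q^*\omega)_{r\varepsilon w}(w,\dot w)\,dr .$$
This is smooth in $(\varepsilon,q,w)$, including at $\varepsilon=0$, and
$$\partial_wa_\varepsilon(q,w)\,\xi=\oint(\Phi_q^*\omega)_{\varepsilon w}(\xi,\dot w),\qquad a_0(q,w)=\tfrac12\oint\omega_q(w,\dot w).\tag{3.2}$$

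### 3.2. Elimination of the fast variables

We introduce a dual variable $u\in L^2(S^1,N_q)\setminus\{0\}$ and the functional
$$\Psi_\varepsilon(q,w,u)=a_\varepsilon(q,w)-\langle u,Sw\rangle+\|u\| .$$
Write
$$u=\rho\theta+v,\qquad \rho>0,\quad \theta\in S(E_q),\quad v\in E_q^\perp .$$
The space $E_q^\perp$ consists of the constants and the harmonics of order greater than $K$. We shall eliminate $z=(w,\rho,v)$ at fixed $(q,\theta)$.

Let $\partial^{-1}$ be the inverse of $d/dt$ on loops of mean zero, and put $\mathcal K=B_q\partial^{-1}$. This operator is symmetric and acts on the $k$-th harmonic as $\mathbf B_q/k$. Hence $f(q,\theta)=\langle\mathcal K\theta,\theta\rangle$.

Let $\mathcal H^0_q$ be the closure of $\mathcal H_q$ in $L^2$. By (3.2), the $L^2$-gradient $\nabla_z\Psi_\varepsilon$ is a smooth map from an open subset of $\mathcal H_q\times\mathbb R\times E_q^\perp$ to $\mathcal H_q^0\times\mathbb R\times E_q^\perp$. It depends smoothly on $(\varepsilon,q,\theta)$.

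**Lemma 3.2.** *Assume $f=f(q,\theta)>b_*/(K+1)$. Then $\nabla_z\Psi_0$ vanishes at the point $z_0$ given by*
$$\rho=1/f,\qquad v=0,\qquad w=\rho\,G_q\partial^{-1}\theta ,$$
*and its differential at $z_0$ is an isomorphism. Moreover $\Psi_0(q,\theta,z_0)=1/(2f)$.*

*Proof.* Let $\Pi$ be the orthogonal projection onto $E_q^\perp$. The three components of the gradient are
$$\xi\mapsto\oint\omega_q(\xi,\dot w-G_qu),\qquad -\langle\theta,Sw\rangle+\frac{\rho}{\|u\|},\qquad -\Pi Sw+\frac v{\|u\|}.$$
At $z_0$ we have $\dot w=G_qu$ and $Sw=\rho\mathcal K\theta\in E_q$, so all three vanish. Also $a_0=\frac12\langle u,Sw\rangle=\frac12\rho^2f$. Therefore $\Psi_0=\rho-\frac12\rho^2f=1/(2f)$.

Consider a variation $(w',\rho',v')$ and set $u'=\rho'\theta+v'$. A bar denotes the mean value. The linearized system is
$$\oint\omega_q(\xi,\dot w')-\langle u',S\xi\rangle=\langle r_1,\xi\rangle\quad(\xi\in\mathcal H^0_q),$$
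$$-\langle\theta,Sw'\rangle=r_2,\qquad -\Pi Sw'+fv'=r_3 .$$
We solve it in four steps.

1. Testing the first equation on constant $\xi\in N_q$ determines $\overline{v'}$.
2. Testing it on $\xi$ of mean zero gives $w'=\overline{w'}+G_q\partial^{-1}(u'-\overline{v'})+w_1$. Here $\overline{w'}\in N_q$ is still unknown, and $w_1\in H^1$ is determined by $r_1$. This step uses only the nondegeneracy of $\omega_q$ on $T_qW$.
3. Since $\mathcal K$ preserves $E_q$ and $f>0$, the second equation determines $\rho'$.
4. The constant part of the third equation determines $\overline{w'}$. On the harmonics of order greater than $K$, the third equation prescribes $(f-\mathcal K)v'$. There $\|\mathcal K\|\le b_*/(K+1)<f$, so it has a unique solution.

Each step is bounded, which proves the lemma. ∎

The set $X^{\bar s}$ is compact and contained in $\{f>b_*/(K+1)\}$. For small $|\varepsilon|$, the implicit function theorem gives a unique solution $z_\varepsilon(q,\theta)$ of $\nabla_z\Psi_\varepsilon=0$ near $z_0$, on a fixed neighborhood of $X^{\bar s}$. It is smooth in $(\varepsilon,q,\theta)$, and equivariant by uniqueness. We define
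$$F_\varepsilon(q,\theta)=2\,\Psi_\varepsilon\big(q,\theta,z_\varepsilon(q,\theta)\big).$$
This function is smooth and invariant, and $F_0=1/f$.

### 3.3. From critical points to orbits

We now complete the proof of Theorem 2.1.

**Item (a).** Let $(q,\theta)$ be a critical point of $F_\varepsilon$. The variables $(\theta,\rho,v)$ are local coordinates for $u$. Hence the corresponding $(q,w,u)$ is a critical point of $\Psi_\varepsilon$ in all variables. The equation in $u$ gives
$$u=\tau Sw,\qquad\|Sw\|=1,\qquad \tau=\|u\|=1/f+O(\varepsilon).\tag{3.3}$$
In a local orthonormal trivialization of $N$, the remaining equations say that $(q,w)$ is a critical point of $a_\varepsilon-\frac\tau2\|Sw\|^2$.

The loop $w$ is bounded in $H^1$, so Lemma 3.1 applies to $\varepsilon w$ for small $\varepsilon>0$. By (3.1), the loop $\gamma=\Phi_q(\varepsilon w)$ is then a critical point of $\mathcal A-\tau\oint H$ in $H^1(S^1,W)$. This means $\dot\gamma=\tau X_H(\gamma)$. Thus $H$ is constant on $\gamma$, and (3.3) shows that its value is $\varepsilon^2/2$.

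**Item (b).** By Lemma 3.1, $\gamma$ determines $(q,w)$. By (3.3), $\theta$ is the normalized projection of $Sw$ onto $E_q$. All these constructions commute with time translations.

**Item (c).** Differentiating the equation for $z_\varepsilon$ shows that the kernel of the Hessian of $F_\varepsilon$ injects into that of $\Psi_\varepsilon$. Consider
$$a_\varepsilon(q,w)-\langle u,Sw\rangle+\frac{\|u\|^2}{2\tau}+\frac\tau2 .$$
Its partial Hessians in $\tau$ and in $u$ are both invertible. Eliminating $\tau$ gives $\Psi_\varepsilon$. Eliminating $u$ gives $\varepsilon^{-2}\mathcal R$, where
$$\mathcal R(\gamma,\tau)=\mathcal A(\gamma)-\tau\Big(\oint H(\gamma)-\frac{\varepsilon^2}2\Big).$$
The Hessians of $\Psi_\varepsilon$ and $\mathcal R$ therefore have isomorphic kernels.

Let $\phi^t$ be the flow of $X_H$. An element $(\xi,\tau')$ of the kernel for $\mathcal R$ satisfies
$$\xi(t)=T\phi^{\tau t}\,\xi(0)+\tau' t\,X_H(\gamma(t)),\qquad \xi(2\pi)=\xi(0),\qquad \oint dH(\xi)=0 .$$
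The function $dH(\xi)$ is constant, hence zero. So $\xi(0)$ projects to a fixed vector of the linearized return map. If the orbit is nondegenerate, then $\xi(0)\in\mathbb RX_H$, and consequently $\tau'=0$. The kernel is one-dimensional, as required. ∎

By item (b), critical circles correspond injectively to pairs formed by an orbit and a covering multiplicity $m$. The isotropy group of such a circle is $\mathbb Z_m$.

### 3.4. Proof of Corollary 2.2

Take $K=1$ and $1/b_*<\bar s<2/b_*$. We have $\min F_0=1/b_*$, while $F_0=\bar s$ on $\{f=1/\bar s\}$. For small $\varepsilon$, the minimum of $F_\varepsilon$ on $X^{\bar s}$ is therefore interior. It gives an orbit of period $2\pi/b_*+O(\varepsilon)$.

Next choose $q$ maximizing $\beta=b_1(q)+\dots+b_{n(q)}(q)$, and let $L$ be the largest integer less than $\beta/b_*$. For all large $s$,
$$s\beta-n(q)>L(b_*s+1).$$
Choose such an $s$, together with $K$ and $\bar s$, so that $s<\bar s<(K+1)/b_*$ and $1/s$ is a regular value of $f$. This is possible by Sard's theorem.

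The fiber of $X^s$ over $q$ contains the unit sphere of the sum of the eigenspaces of $\mathcal K$ with eigenvalue at least $1/s$. This space has complex dimension
$$d=\sum_j\lfloor sb_j(q)\rfloor>L(b_*s+1).$$
By Theorem A.1, $F_\varepsilon$ has at least $d$ critical circles in $X^s_\varepsilon$.

Suppose that one of them comes from an $m$-fold cover. Then $\theta_k=0$ unless $m$ divides $k$, so $f\le b_*/m$ on this circle. Since $1/f\le s+O(\varepsilon)$ there, we get $m\le b_*s+1$. Each orbit thus accounts for at most $b_*s+1$ circles. There are more than $L$ distinct orbits, which is the claim. ∎

## 4. Resonant windows

### 4.1. Choice of the window

For $y\ge y_0$, let $R(y)$ be the rank of the map
$$H_*(\{g\ge y\})\to H_*(\{g\ge y_0\}).$$
This function is integer-valued and non-increasing. It is constant near the regular value $y_0$ and vanishes for $y>b_*$. It therefore has finitely many jumps $y_1,\dots,y_\ell\in(y_0,b_*]$. Their sizes $m_a=R(y_a-0)-R(y_a+0)$ satisfy
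$$\sum_am_a=\dim H_*(\{g\ge y_0\}).\tag{4.1}$$
If $y_0\le y'<y_a<y''$, the exact sequence of the pair gives
$$\dim H_*(\{g\ge y'\},\{g\ge y''\})\ge R(y')-R(y'')\ge m_a.\tag{4.2}$$

By Dirichlet's approximation theorem, there are arbitrarily large $s_0$ and integers $k_a$ such that
$$|s_0y_a-k_a|<\kappa y_0/4,\qquad a=1,\dots,\ell .$$
Then $|k_a/y_a-s_0|<\kappa/4$. For $s_0$ large, the $k_a$ are positive and pairwise distinct.

Fix $K>b_*(s_0+\kappa)$. By Sard's theorem we may choose
$$s_-\in(s_0-\kappa/2,\,s_0-\kappa/4),\qquad s_+\in(s_0+\kappa/4,\,s_0+\kappa/2)$$
so that $1/s_\pm$ are regular values of $f$. If $s_0$ was taken large enough, then $s_->1/b_*$, $k_a\le K$, and
$$y_0<\frac{k_a}{s_+}<y_a<\frac{k_a}{s_-}.\tag{4.3}$$

### 4.2. A second circle action

Besides time translation, $f$ is invariant under the scalar action
$$(\theta_1,\dots,\theta_K)\mapsto(e^{i\alpha}\theta_1,\dots,e^{i\alpha}\theta_K).$$
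The two actions commute. Hence the scalar action descends to the compact pair $(Y_+,Y_-)=(X^{s_+}/S^1,X^{s_-}/S^1)$, with finitely many orbit types.

The class of $\theta$ is fixed exactly when the two generators are proportional at $\theta$. This means that $\theta_k=ck\,\theta_k$ for some real $c$ and all $k$, which happens if and only if only one component $\theta_k$ is non-zero. The fixed set in $S(E)/S^1$ is thus a disjoint union of $K$ copies of $\mathbb P(N_{\mathbb C})$. On the $k$-th copy, $f=g/k$.

A critical point of $g$ on one of these copies lifts to a critical circle of $f$. So the numbers $k/s_\pm$ are regular values of $g$. All the spaces involved are then compact manifolds with boundary, or quotients of such manifolds by smooth circle actions. Their Čech and singular Betti numbers agree.

Theorem A.3, followed by (4.3) and (4.2), gives
$$\dim H_*(Y_+,Y_-)\ \ge\ \sum_{k=1}^K\dim H_*\big(\{g\ge k/s_+\},\{g\ge k/s_-\}\big)\ \ge\ \sum_am_a .$$
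The last inequality uses that the $k_a$ are distinct. Together with (4.1), this proves Theorem 2.3. ∎

### 4.3. Proof of Corollary 2.4

By Theorem A.4, there is $\tau_*>0$ such that every non-constant periodic orbit in a fixed compact neighborhood of $M$ has minimal period at least $2\pi\tau_*$. Apply Theorem 2.3 with $\kappa=\tau_*/2$. Then apply Theorem 2.1 with some $\bar s\in(s_+,(K+1)/b_*)$, and put $T=2\pi\bar s$.

For small $\varepsilon$, the pair $(X^{s_+}_\varepsilon,X^{s_-}_\varepsilon)$ is equivariantly diffeomorphic to $(X^{s_+},X^{s_-})$. The critical circles with values in $[s_-,s_+]$ give orbits of period at most $T$. They are nondegenerate by Theorem 2.1(c). By Theorems A.2 and 2.3, there are at least $\dim H_*(\{g\ge y_0\})$ such circles.

The periods attached to two of these circles differ by at most $2\pi\kappa+O(\varepsilon)<2\pi\tau_*$. If the two orbits have the same image, their periods are therefore equal. The two loops are then time translates of each other, and the circles coincide by Theorem 2.1(b). This proves the first assertion.

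Under Assumption 1.2, choose $0<y_0<\min_M b_n$. Every critical value of $g$ is an eigenvalue of some $\mathbf B_q$, so $y_0$ is regular. The form $\mathbf B-y_0$ is positive on $N^+$ and negative on its orthogonal complement. Shrinking the component orthogonal to $N^+$ thus retracts $\{g\ge y_0\}$ by deformation onto $\mathbb P(N^+)$. By the Leray–Hirsch theorem,
$$\dim H_*(\{g\ge y_0\})=\dim H_*(\mathbb P(N^+))=n\,\mathrm{SB}(M).\qquad∎$$

## 5. Second reduction

### 5.1. Elimination of the higher harmonics

We prove Theorem 2.5. Choose $\bar s>1/\min_M b_n$ and $K>b_*\bar s$. Regard $N^+$ as a subbundle of the first harmonic in $E$, and let $E'$ be its orthogonal complement in $E$. The sphere bundle $S(N^+)$ lies in the interior of $X^{\bar s}$. Near it we use the equivariant coordinates
$$(q,\theta,\zeta)\mapsto\Big(q,\frac{\theta+\zeta}{\sqrt{1+|\zeta|^2}}\Big),\qquad\theta\in S(N^+_q),\quad\zeta\in E'_q .$$
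Since $\mathcal K$ preserves $N^+$ and $E'$, we have
$$f=\frac{g(q,[\theta])+\langle\mathcal K\zeta,\zeta\rangle}{1+|\zeta|^2}.$$
Thus $\partial_\zeta f=0$ at $\zeta=0$, and the Hessian in $\zeta$ is $2(\mathcal K-g)|_{E'}$. The positive eigenvalues of $\mathcal K$ on $E'$ are the numbers $b_j(q)/k$ with $2\le k\le K$.

Let $C\subset\mathbb P(N^+)$ be the critical set of $g|_{\mathbb P(N^+)}$. As $N^+$ is invariant under $\mathbf B$, the points of $C$ are also critical for $g$ on $\mathbb P(N_{\mathbb C})$. By Assumption 1.3, the Hessian above is invertible over $C$, and hence over a compact neighborhood $\mathcal U$ of $C$.

The implicit function theorem gives a smooth equivariant solution $\zeta_\varepsilon(q,\theta)$ of $\partial_\zeta F_\varepsilon=0$ over $\mathcal U$, with $\zeta_0=0$. Substituting it in $F_\varepsilon$ yields a function $\tilde p_\varepsilon$ on $\mathcal U$, with $\tilde p_0=1/g$. Distinct critical points of $\tilde p_\varepsilon$ give distinct critical circles of $F_\varepsilon$.

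Let $\chi$ be supported in the interior of $\mathcal U$ and equal to $1$ near $C$. On $\mathbb P(N^+)$, define
$$p_\varepsilon=\frac1g+\chi\cdot\Big(\tilde p_\varepsilon-\frac1g\Big).$$
Then $p_\varepsilon\to1/g$ in $C^1$. For small $\varepsilon$, all critical points of $p_\varepsilon$ therefore lie in the interior of $\{\chi=1\}$, where $p_\varepsilon=\tilde p_\varepsilon$.

The corresponding critical circles of $F_\varepsilon$ have a non-zero first harmonic, so their isotropy is trivial. By Theorem 2.1(b), the associated loops are not multiple covers, and distinct circles give distinct orbits. Their periods are at most $2\pi\bar s+O(\varepsilon)$. ∎

### 5.2. Proof of Corollary 2.6

Theorem 2.5 gives the bound by the number of critical points. Let $c$ be the first Chern class of the tautological line bundle on $\mathbb P(N^+)$. By the Leray–Hirsch theorem, the cohomology of $\mathbb P(N^+)$ over any field is a free module over that of $M$, with basis $1,c,\dots,c^{n-1}$. Its cup-length is thus at least $\mathrm{CL}(M)+n-1$. By the Lusternik–Schnirelmann theorem, $p_\varepsilon$ has at least $\mathrm{CL}(M)+n$ critical points. ∎

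## Appendix A. Four classical results

In the first two statements, $X$ is a compact manifold with boundary carrying a smooth locally free circle action. The function $F$ is smooth and invariant, and $\partial X$ is its maximal level set, assumed regular.

**Theorem A.1** (Fadell–Rabinowitz [10]). *Suppose that $X$ contains an equivariant copy of the unit sphere of a complex representation of $S^1$ of dimension $d$ with no trivial summand. Then $F$ has at least $d$ critical circles.*

Indeed, the $(d-1)$-st power of the rational Euler class of the action is non-zero on such a sphere, while the Euler class vanishes near each circle.

**Theorem A.2** (equivariant Morse inequality [25]). *Let $s$ be a regular value of $F$. If the critical circles in $\{F\ge s\}$ are nondegenerate, their number is at least $\dim H_*(X/S^1,\{F\le s\}/S^1;\mathbb Q)$.*

A circle of index $\lambda$ and isotropy $\mathbb Z_m$ contributes the homology of $(D^\lambda/\mathbb Z_m,S^{\lambda-1}/\mathbb Z_m)$, which has dimension at most one over $\mathbb Q$.

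**Theorem A.3** (Smith–Borel inequality [6, Chapter III, §10]). *Let a circle act with finitely many orbit types on a pair $(Y,Y')$ of compact finite-dimensional metrizable spaces. Then the fixed sets satisfy*
$$\dim\check H^*(Y^{S^1},Y'^{S^1};\mathbb Q)\le\dim\check H^*(Y,Y';\mathbb Q).$$

**Theorem A.4** (Yorke [28]). *A non-constant periodic orbit of a $\Lambda$-Lipschitz vector field on a Euclidean space has period at least $2\pi/\Lambda$.*

This applies to a smooth vector field on a compact subset of a manifold, after embedding the manifold and extending the field.

## References

[1] H. Amann, E. Zehnder. Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations. *Ann. Scuola Norm. Sup. Pisa* 7 (1980).

[2] V. I. Arnold. First steps in symplectic topology. *Russian Math. Surveys* 41 (1986).

[3] V. Assenza. Magnetic curvature and existence of a closed magnetic geodesic on low energy levels. *Int. Math. Res. Not.* (2024).

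[4] V. Assenza, G. Benedetti, L. Macarini. Periodic magnetic geodesics with every low energy: existence and localization. Preprint.

[5] A. Banyaga, D. Hurtubise. A proof of the Morse–Bott lemma. *Expo. Math.* 22 (2004).

[6] G. Bredon. *Introduction to compact transformation groups.* Academic Press, 1972.

[7] E. Çineli, V. Ginzburg, B. Gürel. Closed orbits of dynamically convex Reeb flows: towards HZ- and multiplicity conjectures. Preprint (2024).

[8] F. Clarke. A classical variational principle for periodic Hamiltonian trajectories. *Proc. Amer. Math. Soc.* 76 (1979).

[10] E. Fadell, P. Rabinowitz. Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems. *Invent. Math.* 45 (1978).

[11] V. Ginzburg. New generalizations of Poincaré's geometric theorem. *Funct. Anal. Appl.* 21 (1987).

[12] V. Ginzburg, B. Gürel. Periodic orbits of twisted geodesic flows and the Weinstein–Moser theorem. *Comment. Math. Helv.* 84 (2009).

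[13] V. Ginzburg, E. Kerman. Periodic orbits in magnetic fields in dimensions greater than two. *Contemp. Math.* 246 (1999).

[15] B. Gürel. Totally non-coisotropic displacement and its applications to Hamiltonian dynamics. *Commun. Contemp. Math.* 10 (2008).

[16] B. Helffer, Y. Kordyukov, N. Raymond, S. Vũ Ngọc. Magnetic wells in dimension three. *Anal. PDE* 9 (2016); arXiv:1505.03434.

[18] E. Kerman. Periodic orbits of Hamiltonian flows near symplectic critical submanifolds. *Int. Math. Res. Not.* (1999).

[19] Y. Long, C. Zhu. Closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$. *Ann. of Math.* 155 (2002).

[21] J. Moser. Periodic orbits near an equilibrium and a theorem by Alan Weinstein. *Comm. Pure Appl. Math.* 29 (1976).

[22] F. Schlenk. Applications of Hofer's geometry to Hamiltonian dynamics. *Comment. Math. Helv.* 81 (2006).

[23] E. Shelukhin. On the Hofer–Zehnder conjecture. *Ann. of Math.* 195 (2022).

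[24] M. Usher. Floer homology in disk bundles and symplectically twisted geodesic flows. *J. Mod. Dyn.* 3 (2009).

[25] A. Wasserman. Equivariant differential topology. *Topology* 8 (1969).

[26] A. Weinstein. Normal modes for nonlinear Hamiltonian systems. *Invent. Math.* 20 (1973).

[27] A. Weinstein. Bifurcations and Hamilton's principle. *Math. Z.* 159 (1978).

[28] J. Yorke. Periods of periodic solutions and the Lipschitz constant. *Proc. Amer. Math. Soc.* 22 (1969).
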